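\documentclass{amsart}
\usepackage{amssymb,amsfonts,mathtools,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\te}{\mathsf{e}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ul}{\underline{\ell}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\far}{far}
\DeclareMathOperator{\Lip}{Lip}

\title[Unique continuation for stationary varifolds]{Strong unique continuation for stationary integral varifolds}
\author{Claude}
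\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a stationary integral $m$-varifold in a smooth Riemannian manifold. We show that if $V$ has infinite order of contact at one point with a smooth minimal $m$-dimensional submanifold, then $V$ is an integer multiple of that submanifold near the point. The dimension, codimension and multiplicity are arbitrary. In Euclidean space this is the unique continuation conjecture of Brena, Decio and De Lellis. The main estimate is a one-sided comparison of mass and tilt at height $\delta$ with relative error $\exp(-|\log\delta|^c)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An integral $m$-varifold $V$ with weight $\mu$ in a smooth Riemannian manifold $(\cN^{m+n},\bg)$ is called stationary if
\[\int \divg_T X\,d\mu=0\]
for every compactly supported vector field $X$, where $T$ is the approximate tangent plane. Let $M$ be a smooth embedded $m$-dimensional submanifold. We say that $V$ has infinite order of contact with $M$ at $p\in M\cap\spt\mu$ if
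\[\int_{\mathbf B_r(p)}\dist(\cdot,M)^2\,d\mu=O(r^N)\quad\text{as }r\to0,\text{ for every }N.\]
When $V$ and $M$ are both smooth minimal submanifolds, this forces them to agree near $p$, by Aronszajn's theorem \cite{Aro}. Brena, Decio and De Lellis conjectured that in Euclidean space the support of a stationary integral varifold with this property lies in $M$ near $p$ \cite[Conjecture 1.5]{BDD}. They pointed out that the question was open even when $M$ is a plane. We prove the conjecture in every smooth metric.

\begin{thm}\label{main}
Let $V$ be a stationary integral $m$-varifold in $(\cN,\bg)$, and let $M$ be a smooth minimal $m$-dimensional submanifold. If $V$ has infinite order of contact with $M$ at $p$, then $V=Q|M|$ in a neighborhood of $p$, for some positive integer $Q$.
\end{thm}

For $Q=1$, Allard's theorem \cite{All} reduces the statement to the smooth case. For area minimizing currents in Euclidean space it is a theorem of Brena and Decio \cite{BD}. In general the sheets of $V$ may be joined by small necks, and the first variation then involves two different energies. Horizontal variations see the excess of mass, while vertical variations see the tilt. To use Almgren's frequency function \cite{Alm} or a Carleman inequality, one must compare the two with the exact constant.

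To state this comparison, take Fermi coordinates $(x,y)\in\R^m\times\R^n$ along $M$ in which the volume element of $M$ is $dx$. Let $\pi(x,y)=x$, and let $\te=\sum_\alpha|\nabla^Ty^\alpha|^2$ be the tilt. For an integer $Q\ge1$, define measures on $M$ by
\begin{equation}\label{FD}
F=2(\pi_\#\mu-Q\,dx),\qquad D=\pi_\#(\te\mu),\qquad
\Lambda=\pi_\#\big((|y|\sqrt\te+|y|^2)\mu\big).
\end{equation}

\begin{thm}\label{signed}
Fix a relatively compact Fermi chart along a minimal submanifold, and fix $Q,A\ge1$. There are constants $c=c(m,n,Q)>0$ and $C,\delta_0>0$ with the following property. Let $U$ be an open subset of the base, and let $V$ be a stationary integral varifold in $\pi^{-1}(U)$ with
\[|y|\le\delta\text{ on }\spt\mu,\qquad (|F|+D)(U)\le\delta\le\delta_0.\]
If $\Phi:U\to[0,1]$ satisfies $\Lip\Phi\le\delta^{-c}$ and vanishes within distance $\delta^c$ of $\partial U$, then
\[\int\Phi\,d(F-D)\le \exp(-|\log\delta|^c)\,D(U)+C\Lambda(U)+\delta^A.\]
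\end{thm}

The closest earlier work is OpenAI's proof that stationary integral varifolds in Euclidean space are regular almost everywhere \cite{OA1}, together with its sequel on the dimension of the singular set \cite{OA2}. The first one-sided \emph{signed excess} inequality of the above kind is \cite[Theorem 3.1]{OA1}. It is proved in Euclidean space, and its relative error is of the form $\exp(-|\log\delta|^{o(1)})$. Those papers deduce from it a doubling property for the height above a surface fitted to the varifold, so their methods come close to the Euclidean case of Theorem \ref{main}. Theorem \ref{signed} replaces the exponent $o(1)$ by a fixed positive power and allows any smooth metric. We assume no result from \cite{OA1,OA2}.

Our proof of Theorem \ref{signed} has the same outline as the one in \cite{OA1}, to which the following ideas are due. One selects points at which $F-D$ is nonnegative in a cumulative sense, compares the energy at such a point with a truncated height, and packs nested cubes. The induction on $Q$ and Lemma \ref{integer} also come from there. The improvement has two sources. Lemma \ref{ballast} shows directly that tilt lying far from the sheets makes $F-D$ negative. This allows a descent on scales in Section 5, in which the induction on $Q$ is needed only at the last step and does not degrade the rate. In Section 6 we deduce Theorem \ref{main} from a Carleman inequality whose weight is convexified, as in \cite{KT}, according to the decay of $V$ itself.

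Since weighted area is area for a conformal metric, we obtain the following.

\begin{cor}
Let $V$ be an integral varifold in $\R^{m+n}$ that is a self-shrinker, a self-expander or a translator of mean curvature flow. If $V$ has infinite order of contact at a point with a smooth solution of the same equation, then it is an integer multiple of that solution near the point.
\end{cor}

Integrality cannot be omitted, as a sequence of parallel planes with rapidly decreasing weights shows; see \cite[Section C.3]{KF}. Among related results, Brena, De Lellis and Franceschini \cite{BDF} proved that stationary integral varifolds are $C^\infty$ rectifiable. Krummel, Minter and Wickramasekera \cite{KMW} proved frequency estimates for classes of stationary varifolds with an $\epsilon$-regularity property. De Lellis, Hirsch, Lihn and Spolaor \cite{DHLS} constructed flat singular points with infinite topology in smooth metrics. By Theorem \ref{main}, such points have finite order of contact with every smooth minimal submanifold.

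\section{Preliminaries and Height Estimates}

By taking products with $\R^2$, we may assume in both theorems that $m\ge3$. Until the proof of Theorem \ref{signed} at the end of Section 5, all quantities are computed in the Euclidean metric of $\R^m\times\R^n$. Balls are closed. Constants, including those implicit in $\lesssim$, depend only on $m,n,Q$, and the parameter $k$ is large in terms of these.

Let $P$ be the projection onto the tangent plane of an integral varifold $V$. For $v\in\R^m$ put $E(v,v)=|v-Pv|^2$. Then $\te=\tr E$, and
\begin{equation}\label{CS}
|\langle Pv,Y\rangle|\le E(v,v)^{1/2}|Y|\qquad(v\in\R^m,\ Y\in\R^n).
\end{equation}
The Jacobian $J=\sqrt{\det(I-E)}$ of $\pi$ satisfies $0\le2(1-J)\le\te+C\te^2$. By the area formula, $\pi_\#(J\mu)=N\,dx$ for an integer valued function $N$. We define $F,D$ by \eqref{FD} and write
\[\Theta(x,r)=r^{-m}D(B_r(x)),\qquad \varphi_{x,r}(x')=(1-|x'-x|^2/r^2)_+,\qquad\varphi=\varphi_{0,1}.\]

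\begin{defn}
Let $L=100\cdot4^Q$ and $\epsilon\le e^{-\sqrt k}$. We call $B=B_r(x)$ a \emph{$(k,\epsilon)$-ball} if $V$ has bounded support in the open cylinder over $B_{Lr}(x)$, is stationary there for a smooth metric with $|\bg-I|+r|\partial\bg|\le\epsilon$, and
\[D(B_{Lr}(x))\le e^{-k}r^m,\qquad |F|(B_{Lr}(x))\le|B|.\]
If $\epsilon\le e^{-10k}$, we call $B$ a \emph{ball of level $k$} and set $a(B)=re^{-k/2}$. The varifold and the level are regarded as part of the data of $B$.
\end{defn}

These notions are invariant under scaling. If $B_1$ is a $(k,\epsilon)$-ball, then stationarity and the monotonicity formula \cite{All,Sim} give
\begin{gather}
\Big|\int\tr(P\nabla X)\,d\mu\Big|\lesssim\epsilon\int(|X|+|\nabla X|)\,d\mu,\label{var}\\
\mu(\mathbf B_t(z))\ge c(m)t^m\quad\text{for }z\in\spt\mu,\label{lower}
\end{gather}
whenever $\spt X$ and the ambient ball $\mathbf B_t(z)$ lie in the cylinder. We apply \eqref{var} to horizontal fields $\psi(y)X(x)$ and to vertical fields $\eta(x)Y(y)$. Their tangential divergences are
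\[\psi(\divg X-E:\nabla X)+\langle PX,\nabla\psi\rangle
\qquad\text{and}\qquad \eta\tr(P\nabla Y)+\langle P\nabla\eta,Y\rangle .\]

\begin{lem}\label{integer}
Let $\nu$ be a finite measure on the interior of $B_2$ with $\nabla\nu=\divg\Sigma+b$, and let $N\ge0$ be integer valued. Suppose that $\Sigma$, $b$ and $\nu-N\,dx$ have total variation at most $\eta\le\eta_0(m)$. Then $|\nu-Q'dx|(B_1)\le C(m)(Q'+1)\eta$ for some integer $Q'\ge0$.
\end{lem}

\begin{proof}
Extend $\Sigma,b$ by zero and let $v=\Delta^{-1}(\divg\divg\Sigma+\divg b)$. Against a fixed smooth test function, $v$ and $\nabla\nu$ are $O(\eta)$. Since $\nu-v$ is harmonic, it equals $\gamma+O(\eta)$ on $B_{3/2}$ for a constant $\gamma$. The Calder\'on--Zygmund weak type estimate, applied after mollification, gives
\[|\{|N-\gamma|>t\}\cap B_{3/2}|\le C\eta/t.\]
Taking $t$ to be a large multiple of $\eta$ shows that $|\gamma-Q'|\le C\eta$ for an integer $Q'\ge0$. Taking $t=1/2$ then shows that $N=Q'$ outside a set of measure $C\eta$. Thus the negative part of $\nu-Q'dx$ has mass at most $C(Q'+1)\eta$ in $B_{3/2}$. Testing against a smooth cutoff bounds the positive part in $B_1$.
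\end{proof}

Let $B_1$ be a $(k,\epsilon)$-ball. Apply the lemma to $\pi_\#\mu$, first on $B_L$ and then on successively halved balls about $x\in B_{20}$. At each step the previous estimate bounds the mass and identifies the integer as $Q$. Hence there is $\lambda>0$ such that, if $\Theta(x,t)\le\lambda$ for all $t\in[r,1]$, then
\begin{equation}\label{mass}
|F|(B_t(x))\lesssim D(B_{2t}(x))+\epsilon t^m\qquad(r\le t\le20).
\end{equation}

The next lemma is a version of the height bounds in \cite{Alm,Men,BDD}. We can afford to lose a factor $k$, which makes the proof short.

\begin{lem}\label{heights}
Let $B_1$ have level $k$ and put $a=e^{-k/2}$. Let $B'$ denote any ball in $B_{10}$ of radius at least $1/L$. There are constants $C_1,C_2$ and $c_0=c_0(m)>0$ with the following properties.
\begin{enumerate}[(a)]
\item Let $a\le b\le e^{-k/m}$ and $x\in B_{10}$. If $t^2\Theta(x,t)\le b^2$ for all $t\in[C_1b,1]$, then $\mu(B'\times B_{C_2kb}(y))\ge c_0|B'|$ whenever $(x,y)\in\spt\mu$.
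\item There is a set $\bp\subset\R^n$ of at most $N_0(m,n,Q)$ heights of support points over $B_{10}$ such that $\mu(B'\times B_{Cka}(y))\gtrsim1$ for all $y\in\bp$. Moreover, over $B_{10}$,
\[\|\dist(y,\bp)\|_{L^{2+1/m}(\mu)}\lesssim ka,\qquad \sup_{\spt\mu}\dist(y,\bp)\lesssim ke^{-k/m}.\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Choose $0\le\psi\le1$, equal to one on $B_{C_1b}(y)$ and supported in $B_{C_2kb}(y)$, with $\Lip\psi\lesssim(C_2kb)^{-1}$. Let $\chi_t$ be a standard mollifier on $B_t(x)$. By \eqref{lower}, $\int\chi_t\psi\,d\mu\ge c(m)$ at $t=C_1b$. For $t/2\le t'\le t$, write $\chi_t-\chi_{t'}=\divg X$ with $X$ supported in $B_t(x)$ and $|X|+t|\nabla X|\lesssim t^{1-m}$. Testing with $\psi X$ and using \eqref{mass} gives
\[\Big|\int(\chi_t-\chi_{t'})\psi\,d\mu\Big|\lesssim \frac{b^2}{t^2}+\epsilon+\frac{b+\epsilon}{C_2kb}.\]
We reach $t=1$ in $O(k)$ steps. One further step of the same kind reaches the mollifier on $B'$. The total change is $O(C_1^{-2}+C_2^{-1})$, which proves (a) for large $C_1,C_2$.

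(b) Let $\Omega_u$ be the set of $x\in B_{10}$ where the hypothesis of (a) fails for $b=ua$. It is empty when $ua=e^{-k/m}$. For $x\in\Omega_u$, the largest $t_x\le1$ with $t_x^2\Theta(x,t_x)\ge b^2$ satisfies $D(B_{t_x}(x))=b^2t_x^{m-2}$. By \eqref{mass}, $\pi_\#\mu(B_{5t_x}(x))\lesssim t_x^m$. A disjoint Vitali family has $\sum t_x^{m-2}\le u^{-2}$, so
\[\pi_\#\mu(\Omega_u)\lesssim u^{-2m/(m-2)}.\]
Fix $u_0$ for which this is less than $c_0|B_1|$. Let $\bp$ be a maximal $3C_2ku_0a$-separated set of heights of support points over $B_{10}\setminus\Omega_{u_0}$. Part (a) gives the lower mass bound, and hence bounds the cardinality. Suppose $u\ge u_0$ and $(x,y)\in\spt\mu$ with $x\in B_{10}\setminus\Omega_u$. By (a), the set $B_1\times B_{C_2kua}(y)$ contains a support point that does not lie over $\Omega_{u_0}$. Thus $\dist(y,\bp)\lesssim kua$, and both bounds follow.
\end{proof}

For every ball $B$ of some level, we fix such a set $\bp(B)$ by scaling. Let $B'\subset10B$ be a ball of level $k'$ whose radius is between $1/L$ and $1$ times that of $B$. Using (b) for both sets over $B'$, we find that their Hausdorff distance satisfies
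\begin{equation}\label{haus}
\dist_{\mathcal H}(\bp(B),\bp(B'))\lesssim k\,a(B)+k'a(B').
\end{equation}

\begin{defn}
Let $B=B_r(x)$ have level $k$. Put $\sigma(k)=\sqrt{\log k}/k$ and
\[\gap(B)=\frac{\diam\bp(B)}{a(B)},\qquad
\far(B)=\big\{y:\mu\big(B\times B_{k^{6m}a(B)}(y)\big)<c_0|B|\big\}.\]
We call $B$ \emph{good} if
\[\int\varphi_{x,r}\,d(F-D)+\sigma(k)\int_{\{y\in\far(B)\}}\varphi_{x,r}\,\te\,d\mu\le Qk^{-3}e^{-k}r^m,\]
and \emph{bad} otherwise.
\end{defn}

We will show that every ball of large level is good.

\begin{lem}\label{split}
Suppose this is known for all smaller positive values of $Q$. Then every ball of large level $k$ with $\gap(B)\ge e^k$ is good.
\end{lem}

\begin{proof}
Take $B=B_1$. By \eqref{lower}, the heights over $B_{L/2}$ are covered by boundedly many unit balls, whereas $\diam\bp(B)\ge e^{k/2}$. So $V=V_1+V_2$ over the interior of $B_{L/2}$, where the $V_i$ are stationary, have disjoint supports, and have support points over $B_{10}$. Lemma \ref{integer} and \eqref{lower} give multiplicities $Q_1,Q_2\ge1$ with sum $Q$, and $B$ has level $k$ for each $(V_i,Q_i)$. In particular $Q\ge2$. A height that is far for $V$ is far for each $V_i$, so we may add the two inequalities.
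\end{proof}

\section{Contact Sets for the Signed Excess}

Let $B_1$ be a $(k,\epsilon)$-ball. Fix any measure $\varrho\lesssim\epsilon\,\pi_\#\mu$ such that
\begin{equation}\label{rho}
\Big|\int(\divg X-E:\nabla X)\,d\mu\Big|\le\int(|X|+|\nabla X|)\,d\varrho
\end{equation}
for all compactly supported horizontal fields $X(x)$. One exists by \eqref{var}. Lemma \ref{integer} gives
\begin{equation}\label{totalF}
|F|(B_2)\lesssim(D+\varrho)(B_4).
\end{equation}

We first make the horizontal identity exact. By the Hahn--Banach theorem, the functional in \eqref{rho} equals $\int\nabla X:d\Sigma_0+\int X\cdot db$ with $|\Sigma_0|,|b|\le\varrho$. Write $b|_{B_2}$ as the Laplacian of its Newtonian potential, and restrict to $X=\nabla\xi$. We obtain a symmetric matrix valued measure $\Sigma$ on $B_2$ with
\begin{equation}\label{Sigma}
|\Sigma|\lesssim\varrho+\big(|x|^{1-m}*\varrho|_{B_2}\big)dx
\end{equation}
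and $\frac12\int\Delta\xi\,dF=\int\nabla^2\xi:d(\pi_\#(E\mu)+\Sigma)$. Set
\[E'=\pi_\#(E\mu)+\Sigma+|\Sigma|I,\qquad D'=\tr E',\qquad F'=F+2|\Sigma|.\]
Then $E'\ge\pi_\#(E\mu)$ and $\frac12\int\Delta\xi\,dF'=\int\nabla^2\xi:dE'$. For $r<1-|x|$ define
\begin{gather*}
f=r^{2-m}\int\varphi_{x,r}\,dF',\qquad d=r^{2-m}\int\varphi_{x,r}\,dD',\\
\alpha=r^{-m}\int_{B_r(x)}(x'-x)\otimes(x'-x):dE'(x'),\qquad g=4\int_0^r\alpha(x,t)\,\frac{dt}t .
\end{gather*}
In Sections 3 to 5, a dot denotes the derivative in $s=\log r$. The gradient field $(x'-x)\varphi_{x,r}$ gives, for almost every $r$,
\begin{equation}\label{fdot}
\dot f=2(f-d)+4\alpha .
\end{equation}

Given a bounded Borel function $\beta\ge0$, let
\[\Pi(x,r)=2\int_0^rt^{1-m}\int\varphi_{x,t}\,\beta\,dx'\,dt.\]
The \emph{contact set} $\cC$ consists of the points $|x|<1$ such that $g\le f+\Pi$ for all $r<1-|x|$. The following lemma is an analogue of Hopf's maximal ergodic lemma.

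\begin{lem}\label{contact}
We have
\[\int\varphi\,d(F-D)+\int\varphi\beta\le\int_{\cC}\varphi\,d(F-D)_++\int_{\cC}\varphi\beta+C\varrho(B_2).\]
\end{lem}

\begin{proof}
Since $|\Sigma|(B_2)\lesssim\varrho(B_2)$, it suffices to prove this for $F',D'$ without the last term. Suppose first that $F',E',\beta$ are smooth, and put $\nu=F'-D'+\beta$. Let $u$ minimize $\int(\frac12|\nabla u|^2+\nu u)$ among nonnegative functions in $W^{1,2}_0(B_1)$. By the theory of the obstacle problem \cite{KS}, $u\in W^{2,p}$ for all finite $p$, and $\Delta u=\nu1_{\{u>0\}}\le\nu$ almost everywhere. Since $\int\varphi\Delta u=-2m\int u\le0$, we have $\int\varphi\nu\le\int_{\{u=0\}}\varphi\nu$. If $u(x)=0$, then \eqref{fdot} gives
\[f-g+\Pi=2\int_0^rt^{1-m}\!\int\varphi_{x,t}\,\nu\ge2\int_0^rt^{1-m}\!\int\varphi_{x,t}\,\Delta u=4r^{-m}\int_{B_r(x)}u\ge0.\]
Thus $x\in\cC$.

In general, mollify $F',E',\beta$. This preserves the exact identity. The functions $f$ and $\Pi$ converge locally uniformly, and $g$ is lower semicontinuous by Fatou's lemma. So an interior limit of contact points of the mollified data lies in $\cC$. Move the mollifier onto the product of $\varphi$ with the indicator of the mollified contact set. The upper limit of the resulting functions is at most $\varphi1_\cC$, and the inequality passes to the limit.
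\end{proof}

The function $\beta$ costs nothing if it vanishes on $\cC$. We now construct such a function that dominates the far tilt.

\begin{lem}\label{ballast}
Let $B_1$ have level $k$, and write $\sigma=\sigma(k)$. There is a choice of $\beta$ such that:
\begin{enumerate}[(a)]
\item $\sigma\int_{\{y\in\far(B_1)\}}\varphi\,\te\,d\mu\le\int\varphi\beta+k^{-4}e^{-k}$;
\item $\beta\lesssim\sigma$, and $\int_{B_r(x)}\beta\lesssim\sigma r^m\sup_{r\le t\le1}\Theta(x,t)$ for $x\in B_1$ and $r\le1/3$;
\item $\beta=0$ on $\cC$;
\item $g(x,k^{-5})\lesssim k^{11m}e^{-k}$ for $x\in\cC\cap B_{1-k^{-4}}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\theta=\log k/k$, $b_0^2=k^{10m}e^{-k}$ and $b^2=\sqrt k\,b_0^2$. Let $\Omega$ be the set of $x\in B_{1-k^{-4}}$ for which
\[t^2\Theta(x,t)\ge b_0^2t^{-\theta}\quad\text{for some }t\in[C_1b,1],\]
and let $t_x$ be the largest such $t$. Equality holds at $t_x$, and $t_x\lesssim k^{-10}$. On this range of radii $t^{-\theta}\le\sqrt k$. By Lemma \ref{heights}(a), all support points over $B_{1-k^{-4}}$ with far height therefore lie over $\Omega$.

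Choose finitely many balls $B^i=B_{t_i}(x_i)$, with $x_i\in\Omega$ and $t_i=t_{x_i}$, so that the $2B^i$ are disjoint and the $10B^i$ cover $\Omega$. By maximality, $D(10B^i)\lesssim D(B^i)$. On $B^i$, the function
\[x\mapsto\int_{B^i\times\R^n}E(x'-x,x'-x)\,d\mu(x',y)\]
is at most $4t_i^2D(B^i)$ and has average at least $t_i^2D(B^i)/(m+2)$. Hence there is $U_i\subset B^i$ with $|U_i|\gtrsim|B^i|$ on which
\begin{equation}\label{glarge}
g(x,k^{-5})\gtrsim t_i^{2-m}D(B^i)=b_0^2t_i^{-\theta}.
\end{equation}
Set $\beta=C\sigma\sum_iD(B^i)|U_i|^{-1}1_{U_i}$. Since $\varphi$ is comparable to a constant on each $10B^i$, (a) holds for large $C$. We have $\Theta(x_i,t_i)\le1$, so $\beta\lesssim\sigma$. The balls $B^i$ meeting $B_r(x)$ with $t_i\le r$ lie in $B_{3r}(x)$. On those with $t_i>r$ we have $\beta\lesssim\sigma\Theta(x,3t_i)$. This proves (b).

Let $x\in U_i$. Any other ball $B^l$ that meets $B_t(x)$ has $t_i+t_l\le t$. By the maximality of $t_i$, we get $\int_{B_t(x)}\beta\lesssim\sigma b_0^2t^{m-2-\theta}$ for $t_i\le t\le k^{-5}$. Therefore
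\[\Pi(x,k^{-5})\lesssim(\sigma/\theta)\,b_0^2t_i^{-\theta}.\]
Here $\sigma/\theta=(\log k)^{-1/2}$. Also $f(x,k^{-5})\lesssim k^{5m}e^{-k}$. Comparison with \eqref{glarge} shows that $x\notin\cC$, which is (c).

For arbitrary $x$, the same division into small and large balls gives $\int_{B_t(x)}\beta\lesssim\sigma\min(t^m,b^2t^{m-2})$. Thus $\Pi\lesssim\sigma kb^2$, and (d) follows from $g\le f+\Pi$.
\end{proof}

\section{Frequency Estimates at Contact Points}

Let $B_1$ be a $(k,\epsilon)$-ball, and let $\beta$ satisfy Lemma \ref{ballast}(b). The choice $\beta=0$ is allowed. Put $q=20m$ and $k_1=\lceil\sqrt{\log k}\,\rceil$. For $x\in B_1$ define
\[j(r)=-\log\sup_{r\le t\le1}\Theta(x,t).\]
Where finite, this function is nondecreasing and $m$-Lipschitz in $s=\log r$. Let $r_*$ be the largest radius with $j\le k_1$, or zero if there is none. By \eqref{mass}, a ball $B_r(x)$ with $r\ge r_*$ and $j(r)\le k^{1/100}$ has level $j(r)-m\log L$. We call these the \emph{small balls} at $x$. Their radii are at most $e^{-k/2m}$.

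A point $x\in\cC$ is \emph{tame} if $1-|x|\ge e^{-\sqrt k}$, and if every small ball at $x$ whose gap is at least the $q$-th power of its level is good.

\begin{prop}\label{tame}
There is $c_1>0$ such that the tame points lie in a Borel set on which $(F-D)_+$ has mass at most $C\exp(-k^{c_1})(|F|+D)(B_2)$.
\end{prop}

The proof occupies this section. Let $K_0=\lceil k^{c_2}\rceil$ and $K_{\nu+1}=K_\nu^{8q}$. We take $c_2>0$ so small that $K_\nu\le\frac12k^{1/100}$ for $\nu\le N_0^2+1$.

Consider first the set where $\sup_{r\le1}\Theta(x,r)\le e^{-K_0}$. By \eqref{mass}, $\pi_\#\mu$ is absolutely continuous on this set and $N=Q$ almost everywhere on it. Over almost every point of it, each sheet has $\te\lesssim e^{-K_0}$. Thus
\[F-D=\pi_\#\big((2(1-J)-\te)\mu\big)\le Ce^{-K_0}D\]
there. From now on we fix a tame point $x$ outside this set.

\subsection{Basic estimates}

Write $s_*=\log r_*\ge-\infty$ and
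\[a(s)=re^{-j(r)/2},\qquad A(s)=\sup_{s_*\le s'\le s}a(s').\]
For integers $i\in[k_1,\frac12k^{1/100}]$ attained by $j$, let $r_i=e^{s_i}$ be the largest radius with $j(r_i)=i$. Put $a_i=a(s_i)$ and $A_i=A(s_i)$. For the least such $i$, read $s_{i-1}$ as $s_*$. Then $\Theta(x,r_i)=e^{-i}$ and $s_{i+1}\ge s_i+1/m$. Moreover,
\begin{equation}\label{bands}
a(s)\lesssim a_ie^{s-s_i}\ \text{ for }s\ge s_{i-1},\qquad
d\gtrsim a_i^2\ \text{ on }[s_i+1,s_i+2].
\end{equation}
In particular $A_i\lesssim\max_{l\le i}a_l$. The Lipschitz bound for $j$ gives $A(s)\le re^{-j/m}$.

By \eqref{mass} and \eqref{Sigma}, $|\Sigma|(B_r(x))\lesssim\epsilon r^m$ on small balls. This error, and those from \eqref{var}, contribute at most $C\epsilon j^Cr^2$ to the identities below. Since $\epsilon\le e^{-\sqrt k}$, this is smaller than $e^{-j}a^2$.

Put $Z=f-g+\Pi\ge0$ and $\sigma=\sigma(k)\le k^{-1/2}$. By \eqref{mass}, \eqref{fdot} and Lemma \ref{ballast}(b),
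\begin{equation}\label{Z}
\dot Z=2(f-d)+\dot\Pi,\qquad |f|+d\lesssim a^2,\qquad
0\le\dot\Pi\lesssim\sigma a^2,\qquad\Pi(r_*)\lesssim\sigma r_*^2.
\end{equation}

\begin{lem}\label{radial}
Let $K_0\le K\le i\le\frac12k^{1/100}$ be integers. Suppose that $i=K$, or that all small balls with $s_K\le s\le s_i+2$ are good. Then $A_i^2\lesssim K^{2q+3}g(s_i+4)$.
\end{lem}

\begin{proof}
If $B_r(x)$ is good, then $\dot Z\le Cj^{-3}a^2$. If it is bad, its gap is at most $j^q$. In that case test with $\varphi_{x,4r}(y-y_0)$, where $y_0\in\bp(B_r(x))$. By \eqref{CS} and Lemma \ref{heights}, $d(4r)\lesssim j^qa\sqrt{\alpha(4r)}+e^{-j}a^2$. Also $f(r)\lesssim d(4r)+e^{-j}a^2$ by \eqref{mass}. Hence
\[\dot Z\le Cj^{-3}a^2+Cj^{2q+3}\alpha(4r).\]
We have $Z(r_*)\lesssim r_*^2$, in the limiting sense if $r_*=0$. Integrating and using \eqref{bands}, we obtain for $s_*\le s\le s_i+2$
\[Z+\Pi\lesssim r_*^2+k_1^{-2}A_i^2+K^{2q+3}g(s_i+4).\]
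By \eqref{Z},
\begin{equation}\label{dformula}
d=g+Z-\Pi-\tfrac12\dot Z+\tfrac12\dot\Pi .
\end{equation}
Integrating this over $[s_l+1,s_l+2]$ bounds $a_l^2$ by the same expression for every $l\le i$. After absorbing, $A_i^2\lesssim r_*^2+K^{2q+3}g(s_i+4)$.

Suppose that $r_*>0$. The heights over $B_{10r_*}(x)$ are covered by boundedly many balls of radius $r_*$. So there is $Y(y)$ with $\nabla Y=I$ and $|Y|\lesssim r_*$ near these heights. Testing with $\varphi_{x,r}Y$ gives $e^{-k_1}r_*^2\lesssim r_*\sqrt\alpha$ on $[s_*+1,s_*+2]$. Thus $r_*^2\lesssim e^{2k_1}g(s_*+2)$, and $e^{2k_1}\le K$.
\end{proof}

\subsection{A height function on an interval of scales}

Let $\bp=\bp(B_{r_{K_0}}(x))$. Summing \eqref{haus} over dyadic radii gives
\begin{equation}\label{drift}
\dist_{\mathcal H}(\bp(B_r(x)),\bp)\lesssim j^2A(s)\qquad(s\ge s_{K_0}).
\end{equation}
Indeed, the radii for which $j$ lies in a fixed unit interval contribute a geometric series.

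The intervals $[K_\nu^{2q}A_{K_\nu},K_{\nu+1}^{2q}A_{K_{\nu+1}})$ are disjoint. So for some $\nu\le N_0^2$, the interval contains no distance between two points of $\bp$. Write $K=K_\nu$, $K'=K_{\nu+1}$ and $w=K'^{2q}A_{K'}$. Let $\bp'$ be a maximal $K^{2q}A_K$-separated subset of $\bp$. Its points are then at least $w$ apart. In what follows, $s_K\le s\le s_{K'}+2$.

If $\bp'$ is a single point, put $h(y)=\dist(y,\bp')^2$ and $d_1=0$. Otherwise put
\[h(y)=\zeta(\dist(y,\bp'))^2,\qquad
d_1=r^{2-m}\int_{\{\dist(y,\bp')\ge w/4\}}\varphi_{x,r}\,\te\,d\mu.\]
Here $\zeta$ is smooth, $\zeta(t)=t$ for $t\le w/4$, $\zeta$ is constant for $t\ge w/3$, $0\le\zeta'\le1$ and $|\zeta''|\lesssim1/w$. In this second case, \eqref{drift} shows that every ball in our range has gap $\gtrsim K'^{2q}$, so it is good. By \eqref{drift} and Lemma \ref{heights}(b), the heights occurring in $d_1$ are far for each of these balls. Therefore
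\begin{equation}\label{neg}
d_1\lesssim(\log K)^{-1/2}\,j\,(Cj^{-3}a^2-\dot Z).
\end{equation}

For $K\le i\le K'$ define
\[S_i=K^{4q}A_K^2+\sum_{K<l\le i}a_l^2,\qquad u_i=a_i^2/S_i.\]
Let $S(s)=S_K$ for $s\le s_K+2$, and $S(s)=S_i$ for $s_{i-1}+2<s\le s_i+2$ with $i>K$. By \eqref{bands} and \eqref{Z},
\begin{equation}\label{Sbounds}
a^2+\int_{s_K}^sa^2\lesssim S,\qquad\Pi\lesssim\sigma S,\qquad g+Z\lesssim a^2+\sigma S.
\end{equation}
Let $\vartheta>0$ be a nonincreasing function. Integrating \eqref{neg} by parts and using $Z\ge0$, we obtain in both cases
\begin{equation}\label{farint}
\int_{s_K}^s\vartheta d_1\lesssim\vartheta(s_K)S_K+(\log K)^{-1/2}\int_{s_K}^s\vartheta Z\,dj+K^{-2}\int_{s_K}^s\vartheta a^2.
\end{equation}

Now set
\[H=r^{-m}\int_{B_r(x)\times\R^n}h\,d\mu,\qquad
\tilde d=r^{-m}\int_{B_r(x)\times\R^n}\langle P(x'-x),\nabla h\rangle\,d\mu .\]

\begin{lem}\label{Hlemma}
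For $s_K\le s'\le s\le s_{K'}+2$ we have $H\lesssim S$ and
\[\tilde d^2\le4\alpha H,\qquad|d-\tilde d|\lesssim d_1+e^{-K}a^2,\qquad
\Big|H(s)-H(s')-\int_{s'}^s\tilde d\Big|\lesssim e^{-K/m}S(s).\]
\end{lem}

\begin{proof}
The first inequality follows from \eqref{CS}, since $\sqrt h$ is $1$-Lipschitz. Lemma \ref{heights}(b) and \eqref{drift} give $\sqrt h\lesssim j^{2q}e^{-j/m}r$ on the support over $B_r(x)$. For the second inequality, test with $\frac12\varphi_{x,r}\nabla h$. The Hessian of $h$ is bounded, and it equals $2I$ outside the set defining $d_1$.

For the third, let $r/2\le r'\le r$ and test with $hX$, where
\[X=(x'-x)\int_{r'}^rt^{-m-1}1_{B_t(x)}\,dt,\qquad
\divg X=r'^{-m}1_{B_{r'}(x)}-r^{-m}1_{B_r(x)}.\]
The error is at most $C(e^{-j}\sup h+\epsilon r^2)\lesssim e^{-K/m}a^2$. Sum over dyadic radii. These computations hold when the boundary spheres have no mass, and extend to all radii by right continuity. Finally, $H(s_K)\lesssim S_K$ by \eqref{drift} and Lemma \ref{heights}, and $|\tilde d|\lesssim a^2$. Thus $H\lesssim S$.
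\end{proof}

\subsection{The frequency estimate}

The number $u_i$ measures the frequency at radius $r_i$. If all errors and the term $Z$ were absent, we would have $\dot H=g$ and $\dot g\ge\dot H^2/H$, so $g/H$ could not decrease. The following weaker statement holds in general.

\begin{lem}\label{freq}
$\sum_{K<i\le K'}u_i\ge\sqrt K$.
\end{lem}

\begin{proof}
Suppose not. Call $i>K$ a jump if $u_i\ge1/2$. There are at most $2\sqrt K$ jumps. Put $t_0=K^{7q}$. Since $K'=K^{8q}$, there is an index $i_0$, equal to $K$ or to a jump, that is followed in $(K,K']$ by at least $m(t_0+4)$ consecutive indices which are not jumps. Put $\bar s=s_{i_0}+4$. Normalize all quadratic quantities so that $S_{i_0}=1$, and work on $[\bar s,\bar s+t_0]$. There $S\le e^{2\sqrt K}$, and $S(\bar s)\lesssim1$.

We claim that
\begin{equation}\label{gstart}
g(\bar s)\gtrsim K^{-6q-3}.
\end{equation}
This follows from Lemma \ref{radial} if $i_0=K$, or if $\bp'$ has more than one point. In the remaining case $d_1=0$ and $a_{i_0}^2\ge1/2$. Then \eqref{bands} and Lemma \ref{Hlemma} give $\alpha\gtrsim1$ on $[s_{i_0}+1,s_{i_0}+2]$.

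Let $G$, $\Gamma$ and $\tilde H-H(\bar s)$ be the integrals from $\bar s$ to $s$ of $g$, $Z$ and $\tilde d$, respectively. Since $\sigma t_0\le K^{-2}$, \eqref{dformula} and \eqref{Sbounds} give
\[\int_{\bar s}^sd=G+\Gamma-\tfrac12\dot\Gamma+O(1+K^{-2}S).\]
In the absence of jumps $S_i\le2S_{i-1}$, so \eqref{bands} gives $S\lesssim1+\int_{\bar s}^sd$. Hence $S\lesssim1+G+\Gamma$. By \eqref{farint} with $\vartheta=1$,
\[\int_{\bar s}^sd_1\lesssim1+(\log K)^{-1/2}\Gamma+K^{-2}S.\]
Combining these bounds with Lemma \ref{Hlemma}, we find
\begin{equation}\label{Hlow}
2\tilde H-H\ge(1-CK^{-2})G+\tfrac12(\Gamma-\dot\Gamma)-C.
\end{equation}

Put $t=t_0+s-\bar s\in[t_0,2t_0]$ and
\[W=t^{-K}\Big(g-\frac{2(K+1)}t\tilde H+\frac KtG\Big).\]
With $\gamma=(K+1)/t$, Lemma \ref{Hlemma} gives $\dot g=4\alpha\ge2\gamma\tilde d-\gamma^2H$. Using \eqref{Hlow}, we get
\begin{align*}
\dot W&\ge(K+1)t^{-K-2}\big((K+1)(2\tilde H-H)-KG\big)\\
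&\ge(K+1)^2t^{-K-2}\big(\tfrac12(\Gamma-\dot\Gamma)-C\big).
\end{align*}
Since $t\ge K+2$, integration by parts shows that
\[\int t^{-K-2}(\Gamma-\dot\Gamma)\ge-(2t_0)^{-K-2}\Gamma(\bar s+t_0).\]
At the right endpoint, $g+|\tilde H|+(G+\Gamma)/t_0\lesssim e^{2\sqrt K}$. At the left endpoint, $\tilde H\lesssim1$ and $G=0$. We conclude that
\[g(\bar s)\lesssim K/t_0+K2^{-K}e^{2\sqrt K}.\]
This contradicts \eqref{gstart}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tame}]
Apply \eqref{farint} with $\vartheta=1/S$. By \eqref{bands} and \eqref{Sbounds},
\[\sum_{K<i\le K'}S_i^{-1}\int_{s_i+1}^{s_i+2}d_1\lesssim1+(\log K)^{-1/2}\sum_{K<i\le K'}u_i .\]
Discard the indices for which the integral exceeds a small fixed multiple of $a_i^2$, and those with $u_i<1/k$. By Lemma \ref{freq}, the remaining indices have $\sum u_i\ge\frac12\sqrt K$. For each of them, Lemma \ref{Hlemma} provides $r\in[er_i,e^2r_i]$ with $\tilde d\gtrsim a_i^2$ and $H\lesssim S_i\le ka_i^2$.

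Let $\mathfrak m=(|F|+D)|_{B_2}$. There are $3^m$ dyadic grids such that every ball lies in a cube of comparable size from one of them. Choose such a cube $R_i\supset B_r(x)$. Its density $\mathfrak m(R_i)/|R_i|$ is comparable to $e^{-i}$. By \eqref{mass}, every larger cube of side at most one containing it has density $\lesssim e^{-i}$.

Let $U_i$ be the union of the subcubes of $R_i$ whose density exceeds $k^{10m}$ times that of $R_i$. Then $\pi_\#\mu(U_i)\le Q|U_i|+|F|(R_i)\lesssim k^{-10m}r^m$. By Lemma \ref{heights}(b), $\sqrt h\lesssim\sqrt H+ia_i$ on $\bp(B_r(x))$. So the averaged $L^{2+1/m}$ norm of $\sqrt h$ over $B_r(x)$ is $\lesssim ka_i$. By H\"older's inequality, the part of $\tilde d$ lying over $U_i$ is at most
\[Ca_i\cdot ka_i\cdot k^{-10m/(4m+2)}\lesssim a_i^2/k.\]
The rest is at most $C\sqrt H\,(r^{2-m}D(R_i\setminus U_i))^{1/2}$. It follows that
\[\mathfrak m(R_i\setminus U_i)\gtrsim u_i\,\mathfrak m(R_i).\]

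Sort the indices by the grid, by the dyadic size of $u_i$, and by the residue of $i$ modulo $\lceil11m\log k\r\rceil$. We obtain $u\in[ck^{-1},1/2]$, which we may take to be a power of two, and $p$ nested cubes containing $x$ that satisfy the hypotheses of Lemma \ref{packing} with $\kappa=k^{10m}$. Moreover, $pu\gtrsim\sqrt{K_0}/\log^2k$. There are $O(\log k)$ choices of the grid and of $u$. Hence all such $x$ lie in a Borel set of $\mathfrak m$-measure at most
\[C\log k\,\exp(-c\sqrt{K_0}/\log^2k)\,\mathfrak m(B_2).\]
This proves the proposition with $c_1=c_2/3$.
\end{proof}

\section{The Signed Excess Inequality}

Let $B_1$ be a $(k,\epsilon)$-ball, and let $\beta$ be either zero or the function of Lemma \ref{ballast}. Let $\vartheta\ge e^{-\sqrt k}$, and suppose that every point of $\cC\cap B_{1-\vartheta}$ is tame. Outside $B_{1-\vartheta}$ we have $\varphi\le2\vartheta$. So Lemma \ref{contact}, Proposition \ref{tame} and \eqref{totalF} give
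\begin{equation}\label{conclusion}
\int\varphi\,d(F-D)+\int\varphi\beta\le C\big(\vartheta+\exp(-k^{c_1})\big)e^{-k}+C\varrho(B_4).
\end{equation}

\begin{lem}\label{descent}
If $B$ is a bad ball of large level $k$, there is a bad ball $B'$ of level $k'\in[\sqrt{\log k}-C,k^{1/100}]$ with $\gap(B')\ge k'^q$. If $k^q\le\gap(B)\le e^k$, then also $\gap(B')\ge\gap(B)^{1/4}$.
\end{lem}

\begin{proof}
Take $B=B_1$ and use the function $\beta$ of Lemma \ref{ballast}. If \eqref{conclusion} held with $\vartheta=k^{-4}$, then $B$ would be good. So some $x\in\cC\cap B_{1-k^{-4}}$ is not tame. This provides $B'$ among the small balls at $x$.

For the last assertion, write $\gamma=\gap(B)$, $a=e^{-k/2}$, $\hat\jmath=\min(j,k)$ and $\hat a(r)=re^{-\hat\jmath/2}$. For $r_*\le r\le1/L$, the ball $B_r(x)$ has level $\hat\jmath-m\log L$. If $\hat a\le\gamma^{2/3}a$ on $[r,1/L]$, then summing \eqref{haus} gives
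\begin{equation}\label{track}
\dist_{\mathcal H}(\bp(B_r(x)),\bp(B))\le Ck^2\gamma^{2/3}a\le\gamma a/4 .
\end{equation}
It therefore suffices to show that $\hat a<\gamma^{2/3}a$ on the whole range, for then $\gap(B')\gtrsim\gamma^{1/3}$.

Otherwise, let $r$ be the largest radius with $\hat a(r)=\gamma^{2/3}a$. Then $e^{-j(r)}\ge\gamma^{4/3}e^{-k}$, so the supremum defining $j(r)$ is attained at a radius less than $k^{-6}$. By maximality, that radius is $r$. Test with $\varphi_{x,t}(y-y_0)$, where $y_0\in\bp(B)$ and $2r\le t\le4r$. By \eqref{track} and Lemma \ref{heights}, the averaged $L^2$ norm of $y-y_0$ is $\lesssim\gamma a$. The error from \eqref{var} can be absorbed, because $\epsilon\le e^{-10k}$ and $\gamma\le e^k$. With Lemma \ref{ballast}(d), we obtain
\[\gamma^{4/3}a^2\lesssim\gamma a\sqrt{g(x,k^{-5})}\lesssim\gamma k^{6m}a^2.\]
This is impossible for $\gamma\ge k^{20m}$.
\end{proof}

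\begin{prop}\label{allgood}
Every ball of sufficiently large level is good.
\end{prop}

\begin{proof}
We argue by induction on $Q$; the hypothesis of Lemma \ref{split} is empty when $Q=1$. Fix $k_*$ so large that Lemma \ref{descent} applies above level $k_*$ and Lemma \ref{split} applies above level $\sqrt{\log k_*}-C$.

Starting from a bad ball, apply Lemma \ref{descent} until the level first falls below $k_*$. This produces bad balls $B^1,\dots,B^p$, and $p$ tends to infinity with the initial level. By Lemma \ref{split}, each of them has gap less than the exponential of its level. The quotient $\log(\text{gap})/\log(\text{level})$ is at least $q$ for $B^1$, and it increases by a factor of at least $25$ at each later step. For $B^p$ it is at most $k_*$. Thus $p$ is bounded, and so is the initial level.
\end{proof}

The second condition in the definition of a tame point now holds automatically. Taking $\beta=0$ and $\vartheta=e^{-\sqrt k}$ in \eqref{conclusion}, we find for every $(k,\epsilon)$-ball $B_1$ that
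\begin{equation}\label{local}
\int\varphi\,d(F-D)\le C\exp(-k^{c_1})e^{-k}+C\varrho(B_4).
\end{equation}

\begin{proof}[Proof of Theorem \ref{signed}]
From now on $\mu,\te,F,D$ are the Riemannian quantities, and constants may depend on the chart and on $A$. Put $l=\delta^{1/2m}$. For $z\in\spt\Phi$, make the linear change of the $x$ coordinates given by the square root of the metric of $M$ at $z$. It has determinant one. Let $\varphi_z$ be the function $\varphi_{z,l}$ in these coordinates.

Over $B_{Ll}(z)$, the metric satisfies $|\bg-I|+l|\partial\bg|\le Cl$ for $|y|\le l$. We modify it away from the support so that this holds for all $y$. By Lemma \ref{fermi}, the Euclidean versions of $F$ and $D$ differ from the Riemannian ones by at most $C(lD+\Lambda)$. The same lemma shows that \eqref{rho} holds, after scaling, with $\varrho=C(lD+\Lambda)$.

Define $k$ by $e^{-k}=2l^{-m}D(B_{Ll}(z))+\delta^{A+1}$. Then
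\[\tfrac13|\log\delta|\le k\le(A+1)|\log\delta|,\]
and $B_l(z)$ is a $(k,Cl)$-ball. By \eqref{local},
\[\int\varphi_z\,d(F-D)\le C\big(\exp(-|\log\delta|^{c_1}/3)\,D+\Lambda\big)(B_{Ll}(z))+C\delta^{A+1}l^m.\]
Multiply by $\Phi(z)/\int\varphi_z$ and integrate in $z$. The resulting test function differs from $\Phi$ by $O(l(1+\Lip\Phi))$, and it is supported within distance $Cl$ of $\spt\Phi$. By \eqref{totalF}, $|F|$ has mass at most $C(D+\Lambda)(U)$ on that set. The theorem follows with $c=\min(c_1/2,1/8m)$.
\end{proof}

\section{Unique Continuation along Minimal Submanifolds}

Let $V,M,p$ be as in Theorem \ref{main}, and take Fermi coordinates centered at $p$. Let $\rho(x)$ be the distance from $p$ in $M$. In this section $s=-\log\rho$, and a dot denotes $d/ds$.

By the lower density bound, $|y|=O(\rho^N)$ on $\spt\mu$ near $p$, for every $N$. We restrict $V$ to a small cylinder in which this holds. Testing with $\eta(x)^2y^\alpha\partial_\alpha$ and using Lemma \ref{fermi} gives
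\begin{equation}\label{cacc}
\int\eta^2\te\,d\mu\lesssim\int(\eta^2+|\nabla\eta|^2)|y|^2\,d\mu .
\end{equation}
By Lemma \ref{fermi}, Lemma \ref{integer} applies to $\pi_\#\mu$ on coordinate balls, with errors bounded by $C(D+\Lambda)$. The integers it assigns to substantially overlapping balls agree. So there is an integer $Q$ with $(|F|+D)(B_r)=O(r^N)$ for every $N$, and $Q\ge1$ by the lower density bound. This decay justifies the use of weights with polynomial growth at $p$.

Suppose that $y$ does not vanish on the support in any neighborhood of $p$. Then
\[\ell(s)=-\log\sup\{|y|:(x,y)\in\spt\mu,\ \rho(x)\le e^{-s}\}\]
is finite and nondecreasing, and $\ell(s)/s\to\infty$. By Borel's growth lemma, there are arbitrarily large $s_0$ such that
\[\ell(s_0+1/\ell_0)\le2\ell_0,\qquad\ell_0=\ell(s_0).\]
Indeed, otherwise iteration would make $\ell$ unbounded on a bounded interval. Put
\[\tau=10m\inf_{s>s_0}\frac{\ell(s)}{s-s_0},\qquad t=\tau(s-s_0),\qquad\ul=\max\Big(\ell_0,\frac t{10m}\Big).\]
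Below, $o(1)$ refers to $s_0\to\infty$ and is uniform for $s\ge s_0$. We have
\begin{equation}\label{tau}
\tau\to\infty,\qquad\tau\le20m\ell_0^2,\qquad|y|\le e^{-\ul}\ \text{ on }\spt\mu,\qquad \tau/\rho\le e^{o(1)\ul}.
\end{equation}
Define the weight
\[\psi=3t-\log(1+t)+\tau(e^{-s/2}-e^{-s_0/2}).\]
Then $t\le\psi\le3t$, $\tau\le\dot\psi\le3\tau$ and $\ddot\psi=\tau^2(1+t)^{-2}+\tau\rho^{1/2}/4$.

\begin{lem}\label{carleman}
For all sufficiently large $s_0$ as above,
\[I:=\int_{\{t>1\}}\ddot\psi\,e^{2\psi}\rho^{-m}|y|^2\,d\mu\le1.\]
\end{lem}

\begin{proof}
The integral is finite. Write $\mathcal E$ for any quantity bounded by $o(1)(I+1)$. On the annulus $\{|t-i|<4\}$, whose width is comparable to $\rho/\tau$, each of $\rho$, $e^{2\psi}$, $\ddot\psi$, $\ul$ and $e^{-\ul}$ varies by a bounded factor. Applying \eqref{cacc} on these annuli and using $\tau\rho+\tau^2\ul^{-3}=o(1)\ddot\psi$, we get
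\begin{equation}\label{errors}
\int_{\{t>5\}}e^{2\psi}\rho^{2-m}\Big(|y|\sqrt\te+\big(\rho/\tau+\ul^{-3}\big)\big(\te+\tau^2\rho^{-2}|y|^2\big)\Big)d\mu=\mathcal E.
\end{equation}

Let $\chi(t)$ be smooth and nondecreasing, with $\chi=0$ for $t\le10$ and $\chi=1$ for $t\ge11$. Put $\omega=\chi e^{2\psi}$, and solve $\dot w+(m-2)w=\omega$ with $w(s_0)=0$. Then $0\le w\le\omega/2\tau$. Write
\[b=|\nabla^\perp\rho|^2,\qquad\kappa=\langle\nabla^T\rho,y^\alpha\partial_\alpha\rangle,\]
where $\rho$ is regarded as an ambient function. Since $\nabla\rho$ is orthogonal to $y^\alpha\partial_\alpha$, we have $\kappa^2\le b|y|^2$.

First take $X=-\rho^{3-m}w\nabla^M\rho$. Recall that $\nabla_M^2\rho=(\bg_M-d\rho^2)/\rho+O(\rho)$. Thus
\[\divg_MX=\rho^{2-m}(\dot w-2w+O(\rho^2w))\ge0.\]
Lemma \ref{fermi} and \eqref{errors} give
\[\frac12\int\divg_MX\,dF=\int\rho^{2-m}(\omega b-w\te)\,d\mu+\mathcal E.\]
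Decompose $\divg_MX$ by a partition of unity subordinate to the annuli $\{|t-i|<1\}$. Divide each piece by $Ce^{2\psi}\rho^{2-m}$, evaluated at $t=i$. Then apply Theorem \ref{signed} on $U=\{|t-i|<2\}$, with $\delta=e^{-\ul/2}$ evaluated at $t=i$ and with $A=200m$.

The hypotheses follow from \eqref{tau}, \eqref{cacc} and Lemma \ref{integer} on balls of radius comparable to $\rho/\tau$. The integer on these balls is $Q$, since they can be joined by overlapping chains to such balls arbitrarily near $p$. The terms $\delta^A$ contribute $o(1)$ in total, because $e^{2\psi}\le e^{60m\ul}$. The other errors are covered by \eqref{errors}. We may therefore replace $F$ by $D$, and obtain
\begin{equation}\label{inner}
\int\rho^{2-m}\dot w\,\te\,d\mu\ge2\int\rho^{2-m}\omega b\,d\mu+\mathcal E.
\end{equation}

Next, the field $\rho^{2-m}\dot w\,y^\alpha\partial_\alpha$ gives
\begin{equation}\label{outer}
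\int\rho^{2-m}\dot w\,\te\,d\mu=\int\rho^{1-m}\dot\omega\,\kappa\,d\mu+\mathcal E.
\end{equation}

Finally, let $z=4\omega\dot\psi-\dot\omega$ and test with $|y|^2\rho^{1-m}z\nabla\rho$. We have
\[\divg_T(\rho^{1-m}z\nabla\rho)=-\rho^{-m}\dot z+O\big(e^{2\psi}\rho^{-m}(\tau\rho+\tau^2(\te+|y|))\big).\]
Thus \eqref{tau} and \eqref{errors} give
\begin{equation}\label{height}
2\int\rho^{1-m}z\,\kappa\,d\mu=\int\rho^{-m}\dot z\,|y|^2\,d\mu+\mathcal E.
\end{equation}

Insert $\rho^2b\ge2\dot\psi\rho\kappa-\dot\psi^2|y|^2$ into \eqref{inner}, and use \eqref{outer} and \eqref{height}. The result is
\[\int\big(\tfrac12\dot z-2\omega\dot\psi^2\big)\rho^{-m}|y|^2\,d\mu\le\mathcal E.\]
For $t\ge11$, the expression in parentheses equals $\ddot\psi e^{2\psi}$. The region $t\le11$ contributes $O(\tau^2e^{-2\ell_0})=o(1)$ both to this integral and to $I$. Hence $I\le o(1)(I+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
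By the definition of $\tau$, there is $s_1>s_0$ with $t_1:=\tau(s_1-s_0)\ge5m\ell(s_1)$. Choose a support point with $s\ge s_1$ and $|y|\ge\frac12e^{-\ell(s_1)}$. By \eqref{tau}, on the ambient ball of radius $\frac1{10}e^{-\ell(s_1)}$ about it we have $t\ge t_1-1$ and $|y|\gtrsim e^{-\ell(s_1)}$. Since $\ddot\psi\rho^{-m}\ge1$, the lower density bound gives
\[I\gtrsim e^{2t_1-(m+2)\ell(s_1)}\ge e^{\ell_0}.\]
This contradicts Lemma \ref{carleman} for large $s_0$. Therefore $\spt\mu\subset M$ near $p$, and the constancy theorem \cite{Sim} shows that $V=Q|M|$ there.
\end{proof}

\appendix
\section{Geometry in Fermi Coordinates}

We record the expansions used above. Euclidean versions appear in \cite[Section 2]{OA1}. Coordinates on $M$ with volume element $dx$ are obtained by integrating the volume density in one variable. For an $m$-plane $T$ at $(x,y)$ and $v\in\R^m$, let $E(v,v)$ be the squared $\bg$-distance from $v^i\partial_i$ to $T$. Indices of $E$ are contracted with the metric of $M$. Put $\lambda_*=|y|\sqrt\te+|y|^2$.

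\begin{lem}\label{fermi}
Let $M$ be minimal, and let $X=X^i(x)\partial_i$. Then
\begin{gather*}
\divg_TX=\divg_MX-E:\nabla^MX+O\big(\lambda_*|\nabla^MX|+(\te+|y|^2)|X|\big),\\
\divg_T(y^\alpha\partial_\alpha)=\te+O(\lambda_*),\qquad\tr E=\te+O(\lambda_*).
\end{gather*}
For a function $\rho(x)$ with bounded gradient, $E(\nabla^M\rho,\nabla^M\rho)=|\nabla^\perp\rho|^2+O(\lambda_*)$. The Jacobian of $\pi$ on $T$ is $1+O(\te+|y|^2)$. Where $|\bg-I|\le\epsilon$, the Euclidean and Riemannian versions of $E$, of $\te$ and of the area element differ by $O(\epsilon\te+\lambda_*)$.
\end{lem}

\begin{proof}
We have $\bg_{xx}=\bg_M+O(|y|)$, $\bg_{xy}=O(|y|)$ and $\bg_{yy}=I+O(|y|^2)$. By minimality, $\det\bg_{xx}=1+O(|y|^2)$. These expansions may be differentiated in $x$. For small $\te$, the plane $T$ is a graph of slope $\mathsf Z$, with $|\mathsf Z|^2$ comparable to $\te$. Its area element over $dx$ is
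\[\mathcal A=1+O(|y|^2+|y||\mathsf Z|+|\mathsf Z|^2).\]
The tangential divergence of a coordinate field is the corresponding derivative of $\log\mathcal A$. Hence
\[\divg_T\partial_i=O(\te+|y|^2),\qquad\divg_T\partial_\alpha=O(|y|+\sqrt\te).\]

Let $P$ be the $\bg$-orthogonal projection onto $T$. We have $|\partial_i-P\partial_i|\lesssim\sqrt\te$, $\nabla x^i=\bg_M^{ij}\partial_j+O(|y|)$ and $\nabla y^\alpha=\partial_\alpha+O(|y|)$. Therefore
\[dx^i(P\partial_j)=\delta^i_j-E^i_j+O(\lambda_*),\qquad\sum_\alpha dy^\alpha(P\partial_\alpha)=\te+O(\lambda_*).\]
Together with $\tr P=m$, this proves the displayed formulas and the statement about $\rho$. The Jacobian is $1/\mathcal A$.

Passing to the Euclidean metric changes $E(v,v)$ and $\te$ by factors $1+O(\epsilon)$. The ratio of the two area elements equals $1+O(|y|^2)$ at $\mathsf Z=0$. Its first derivative in $\mathsf Z$ there is $O(|y|)$, and its second derivatives are $O(\epsilon)$. This gives the last claim. When $\te$ is bounded below, the estimates obtained from $\mathcal A$ are immediate.
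\end{proof}

\section{A Packing Lemma}

Let $\mathfrak m$ be a finite measure on $\R^m$, and consider the cubes of side at most one in a fixed dyadic grid. Fix $\kappa>1$ and $0<u<1$. For a cube $R$, let $U(R)$ be the union of its subcubes whose density exceeds $\kappa$ times that of $R$. Call $R$ \emph{marked} if $\mathfrak m(R\setminus U(R))\ge u\,\mathfrak m(R)$.

\begin{lem}\label{packing}
Consider chains of marked cubes $R_1\supset\dots\supset R_p$ in which the density of $R_{l+1}$ exceeds $\kappa$ times the density of every cube containing $R_l$. The union of their last members has measure at most $(1-u)^{p-1}\mathfrak m(\R^m)$.
\end{lem}

\begin{proof}
Let $\mathcal S_1$ consist of the maximal marked cubes. For $R\in\mathcal S_l$, take the maximal subcubes of density greater than $\kappa$ times that of $R$, and inside each of these take the maximal marked cubes. Together these form $\mathcal S_{l+1}$. Then $\mathfrak m(\bigcup\mathcal S_{l+1})\le(1-u)\mathfrak m(\bigcup\mathcal S_l)$. If $R_l$ lies in a member of $\mathcal S_l$, the density hypothesis places $R_{l+1}$ in a member of $\mathcal S_{l+1}$. Induction completes the proof.
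\end{proof}

\begin{thebibliography}{DHLS}

\bibitem[All]{All} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. (2) \textbf{95} (1972), 417--491.

\bibitem[Alm]{Alm} F. J. Almgren, Jr., \emph{Almgren's big regularity paper}, World Scientific, 2000.

\bibitem[Aro]{Aro} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. (9) \textbf{36} (1957), 235--249.

\bibitem[BD]{BD} C. Brena and S. Decio, \emph{Unique continuation for area minimizing currents}, arXiv:2406.07600.

\bibitem[BDD]{BDD} C. Brena, S. Decio and C. De Lellis, \emph{Remarks and conjectures on stationary varifolds}, arXiv:2503.00651.

\bibitem[BDF]{BDF} C. Brena, C. De Lellis and F. Franceschini, \emph{$C^\infty$ rectifiability of stationary varifolds}, arXiv:2503.00649.

\bibitem[DHLS]{DHLS} C. De Lellis, J. Hirsch, Z. Lihn and L. Spolaor, \emph{Stationary varifolds with singularities II}, arXiv:2609.20647.

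\bibitem[KF+]{KF} A. Khaitan, L. Fowl, T. Ortega, A. Kontorovich and S. Arora, \emph{Does a frontier large language model know what it can solve? A 100-conjecture calibration study}, arXiv:2611.28827.

\bibitem[KS]{KS} D. Kinderlehrer and G. Stampacchia, \emph{An introduction to variational inequalities and their applications}, Academic Press, 1980.

\bibitem[KT]{KT} H. Koch and D. Tataru, \emph{Carleman estimates and unique continuation for second-order elliptic equations with nonsmooth coefficients}, Comm. Pure Appl. Math. \textbf{54} (2001), 339--360.

\bibitem[KMW]{KMW} B. Krummel, P. Minter and N. Wickramasekera, \emph{A branch set stratification for stationary varifolds with epsilon-regularity}, arXiv:2606.01511.

\bibitem[Men]{Men} U. Menne, \emph{A Sobolev Poincar\'e type inequality for integral varifolds}, arXiv:0808.3660.

\bibitem[OA1]{OA1} OpenAI, \emph{Almost-everywhere regularity of stationary integral varifolds}, preprint, September 23, 2026, \url{https://github.com/openai/math}.

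\bibitem[OA2]{OA2} OpenAI, \emph{A codimension-one bound for the singular set of a stationary integral varifold}, preprint, October 5, 2026, \url{https://github.com/openai/math}.

\bibitem[Sim]{Sim} L. Simon, \emph{Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ., vol. 3, 1983.

\end{thebibliography}

\end{document}
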